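# The critical two-point function of high-dimensional percolation in a domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical percolation on $\mathbb Z^d$, $d>6$, under the standard two-point hypothesis. We prove that the probability of connecting two points inside a non-tangentially accessible domain, for example a Lipschitz domain, is asymptotic to a multiple of the Dirichlet Green function. The relative error decays as a power of the distances from the points to the boundary and to each other. We deduce the conjecture of Kozma and Nachmias on the corner of a cube, in the sharp form $(c+o(1))n^{2-2d}$. We also obtain the two-point, one-arm and volume exponents of every Lipschitz cone.

## 1. Introduction

We study critical Bernoulli bond percolation on $\mathbb Z^d$ with edges $\{x,y\}$, $0<\|x-y\|_1\le L$. For $S\subset\mathbb R^d$, let $\tau_S(x,y)$ be the probability that $x$ and $y$ are joined by an open path with all its vertices in $S$. Write $\tau=\tau_{\mathbb Z^d}$ and $\langle x\rangle=1+|x|$. We assume throughout that
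$$d>6\quad\text{and}\quad \tau(x,y)\asymp\langle x-y\rangle^{2-d}.\tag{H}$$
This is a theorem for $L=1$, $d\ge11$ [Ha, FH], and for $d>6$ and large $L$ [HHS].

### 1.1 Previous results

Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Kozma and Nachmias [KN, p. 378] conjectured that $\tau_{\Lambda_n}(0,(n,\dots,n))\asymp n^{2-2d}$; see also [CH, §1.1]. Motivated by this conjecture, Chatterjee and Hanson [CH] estimated $\tau_{\Lambda_n}$ at macroscopic distance from the boundary. They also found the half-space exponents: $d-1$ for the boundary-to-bulk two-point function, $3$ for one arm, and $3/4$ for the volume. After further progress in [CHS], Panis and Schapira [PS1] determined the half-space two-point function up to constants.

The general prediction is that $\tau_S$ is comparable to the Green function $g_S$ of simple random walk killed outside $S$. As explained in [PS2, §1.2], this was known only for the whole space and the half-space, and was open even for cubes. For general $S$, [PS2] proves an averaged bound.

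In the whole space, Blanc-Renaudie [B] showed that (H) implies $\tau(0,x)\sim a_*|x|^{2-d}$. The $k$-point functions and the super-Brownian scaling limit are treated in [CCHS2, BH, CCFK], and a robust ratio limit theorem is proved in [CCHS1]. Such limit theorems do not by themselves give boundary estimates up to constants, because errors accumulate over the $\log n$ scales between a boundary point and the bulk.

### 1.2 New results

For an open connected set $\Omega\subset\mathbb R^d$, put $d_\Omega(x)=\operatorname{dist}(x,\partial\Omega)$. Let $G_\Omega$ be its Dirichlet Green function, normalised so that $G_{\mathbb R^d}(x,y)=|x-y|^{2-d}$. We call $\Omega$ *$\kappa$-NTA* (non-tangentially accessible) if:

1. Any $x,y\in\Omega$ are joined by a curve in $\Omega$ of length at most $\kappa|x-y|$, such that for each point $z$ of the curve, the shorter of the two subarcs ending at $z$ has length at most $\kappa d_\Omega(z)$.
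2. For all $\xi\in\partial\Omega$ and $r>0$, the set $B(\xi,r)\setminus\Omega$ contains a ball of radius $r/\kappa$.

The definition is scale invariant. Bounded Lipschitz domains and regions above Lipschitz graphs are NTA.

**Theorem 1.** *There is $a_*=a_*(d,L)>0$, and for each $\kappa$ there are $C,\delta>0$, with the following property. For every $\kappa$-NTA domain $\Omega$ and all distinct $x,y\in\Omega\cap\mathbb Z^d$ with $d_\Omega(x),d_\Omega(y)\ge1$,*
$$\left|\frac{\tau_\Omega(x,y)}{a_*G_\Omega(x,y)}-1\right|\le C\min\{d_\Omega(x),\,d_\Omega(y),\,|x-y|\}^{-\delta}.$$

**Corollary 2.** *There is $r_0=r_0(\kappa)$ with the following property. Let $S=\Omega\cap\mathbb Z^d$, where $\Omega$ is $\kappa$-NTA. Suppose that each of $x,y$ is joined by a path of at most $\ell$ edges in $S$ to a vertex with $d_\Omega\ge r_0$. Then $\tau_S(x,y)\asymp g_S(x,y)$, with constants depending only on $d,L,\kappa,\ell$. In particular, $\tau_{\Lambda_n}(x,y)\asymp g_{\Lambda_n}(x,y)$ uniformly in $n$ and in all $x,y\in\Lambda_n$.*

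Some hypothesis on $S$ is necessary. If $L=1$ and $S$ is a coordinate axis, then $\tau_S$ decays as $p_c^n$ and $g_S$ as $(d-\sqrt{d^2-1})^n$, and $d-\sqrt{d^2-1}<1/(2d-1)\le p_c$.

**Theorem 3 (the corner conjecture).** *There are $c,\delta>0$ such that*
$$\tau_{\Lambda_n}\big(0,(n,\dots,n)\big)=c\,n^{2-2d}\big(1+O(n^{-\delta})\big).$$

A *Lipschitz cone* $\Gamma$ is a rotation of the open region above the graph of a Lipschitz, positively $1$-homogeneous function. Every open convex cone other than $\mathbb R^d$ is an example. Up to a constant factor, $\Gamma$ has a unique positive harmonic function $h$ vanishing on $\partial\Gamma$, and $h$ is homogeneous of some degree $\lambda>0$. Let $h^*(y)=|y|^{2-d-2\lambda}h(y)$ be its Kelvin transform. Write $\mathcal C_S(x)$ for the open cluster of $x$ in $S$.

**Theorem 4 (cone exponents).** *Let $\Gamma$ be a Lipschitz cone. Fix $x\in\Gamma\cap\mathbb Z^d$ that is joined by lattice paths in $\Gamma$ to points arbitrarily far from $\partial\Gamma$. There are $V(x),\delta>0$ such that, for $y\in\Gamma\cap\mathbb Z^d$,*
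$$\tau_\Gamma(x,y)=V(x)h^*(y)+O(|y|^{2-d-\lambda-\delta}).$$
*Moreover, as $n,t\to\infty$,*
$$\mathbb P(\mathcal C_\Gamma(x)\not\subset\Lambda_n)\asymp n^{-2-\lambda},\qquad \mathbb P(|\mathcal C_\Gamma(x)|\ge t)\asymp t^{-(2+\lambda)/4}.$$

The half-space has $\lambda=1$, which gives the exponents of [CH]. The orthant has $\lambda=d$, and a wedge of angle $\varphi$ has $\lambda=\pi/\varphi$.

The main probabilistic step is a quantitative ratio theorem, valid for arbitrary $S$.

**Theorem 5.** *There are $C,\gamma>0$ and a function $e(A,b)\in[0,1]$, with $e(\varnothing,b)=1$, such that the following holds. If $1\le r\le R$, $S\supset\Lambda_R$, $y\notin\Lambda_R$, $A\cup\{b\}\subset\Lambda_r$ and $|A|\le r^{9/2}$, then*
$$|\tau_{S\setminus A}(b,y)-e(A,b)\,\tau_S(0,y)|\le C(r/R)^\gamma\max_{z\in\Lambda_R}\tau_S(z,y).$$

The error exponents come from a compactness argument and are not explicit.

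### 1.3 Method

The function $(A,b)\mapsto\tau_{S\setminus A}(b,y)$ satisfies an exact *linear* system of equations (§2). We show that the bounded whole-space solutions of this system form a one-dimensional space (§3). Compactness turns this Liouville theorem into Theorem 5 (§4). This yields a mean value property with a power-law error (§§5–6). The errors are summable over scales, so the classical boundary Harnack principle carries the asymptotics to the boundary (§7).

Several ideas are borrowed. Section 3 uses an argument of Choquet–Deny type, and extends clusters along straight segments in the spirit of [KN, ASS]. Section 4 uses the compactness method of [AL] and a reflection argument as in [DP]. Section 5 uses the tree splitting of [Hu].

## 2. An exact linear system

We write $\|\cdot\|$ for the sup norm, $\Lambda_r(x)=x+\Lambda_r$, and $\mathcal C=\mathcal C_{\mathbb Z^d}$. Constants depend on $d,L$, and from §6 onwards on $\kappa$. The exponent $\delta>0$ may decrease from line to line. We use the Harris, BK and tree-graph [AN] inequalities and elementary convolution bounds freely.

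A *box* $Q$ is a product of finite integer intervals. Let $\partial Q$ be the set of vertices outside $Q$ with a neighbour in $Q$, and let $d_Q(w)$ be the distance in sup norm from $w$ to $\mathbb Z^d\setminus Q$. For $z\in\partial Q$ put
$$p_Q(x,z)=\sum_{s\in Q,\ s\sim z}\tau_Q(x,s).$$

### 2.1 Inputs

Let $\mathbb H=\{x:x_1\ge0\}$. We use three known consequences of (H):
$$\mathbb P(\mathcal C(0)\not\subset\Lambda_n)\lesssim n^{-2},\tag{2.1}$$
$$\sum_{z\in\partial Q\cap\mathbb H}p_Q(x,z)\lesssim\frac{1+\min(x_1,n)}n\qquad\text{for }x\in\mathbb H,\ Q=\Lambda_n(x)\cap\mathbb H,\tag{2.2}$$
$$\tau_{\mathbb H}(x,y)\lesssim\big(1+\min(x_1,|x-y|)\big)\big(1+\min(y_1,|x-y|)\big)\langle x-y\rangle^{-d}.\tag{2.3}$$
The first is from [KN], and implies that all clusters are finite. The others are the upper bounds in [PS1, Proposition 2.2 and Theorem 1.4], which build on [CH, CHS].

Comparing a box with the half-spaces bounded by its faces and summing (2.3) over hyperplanes gives, uniformly in $Q$ and $x\in Q$,
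$$p_Q(x,z)\lesssim\langle x-z\rangle^{1-d},\qquad\sum_{w:\,d_Q(w)=k}\tau_Q(x,w)\lesssim k,\qquad\sum_{z\in\partial Q}p_Q(x,z)\lesssim1.\tag{2.4}$$

### 2.2 The exploration

A *state* is a pair $(A,b)$ with $A\subset\mathbb Z^d$ finite and $b\in\mathbb Z^d$. A *barrier* for it is a set $D$ that is either a singleton $\{q\}$ with $q\ne b$, or the complement of a box containing $b$. Order $\mathbb Z^d$ by i.i.d. uniform labels, independent of the percolation. Define:

- $K$, the cluster of $b$ in $\mathbb Z^d\setminus(A\cup D)$, which is empty if $b\in A$;
- $Z$, the set of vertices of $D\setminus A$ joined to $K$ by an open edge;
- for $z\in Z$, the set $E_z$, which is the union of $K$ and the clusters in $\mathbb Z^d\setminus(A\cup K)$ of the vertices of $Z$ preceding $z$.

The set $E_z$ is connected, contains $b$ and a neighbour of $z$, and lies in $\mathcal C(b)$. A superscript $S$ denotes the same objects for percolation in $S$. Note that $Z^S\subset Z$, and that the two explorations coincide when $\mathcal C(b)\subset S$.

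**Lemma 6.** *For any $S$ and $y$, the function $F(A,b)=\tau_{S\setminus A}(b,y)$ satisfies*
$$F(A,b)-F(A\cup D,b)=\mathbb E\sum_{z\in Z^S}F(A\cup E_z^S,z).\tag{2.5}$$

*Proof.* The left side is the probability that $b\leftrightarrow y$ in $S\setminus A$ and $y\notin K^S$. Consider the last vertex of $K^S$ on a path from $b$ to $y$. We see that this event occurs exactly when some $z\in Z^S$ is connected to $y$ in $S\setminus(A\cup K^S)$.

A given $z\in Z^S$ is the first such vertex exactly when $z\leftrightarrow y$ in $S\setminus(A\cup E^S_z)$. Revealing $K^S$, $Z^S$ and $E^S_z$ examines only edges with an endpoint in $E^S_z$. The conditional probability of this connection is therefore $F(A\cup E_z^S,z)$. ∎

The two kinds of barrier give, respectively,
$$0\le F(A,b)-F(A\cup\{q\},b)\le\tau(b,q)\,\tau_S(q,y),\tag{2.6}$$
which also holds for $q=b$, and the Simon–Lieb inequality
$$\tau_S(b,y)\le\tau_{S\cap Q}(b,y)+\sum_{z\in\partial Q\cap S}\mathbb P(z\in Z^S)\,\tau_S(z,y).\tag{2.7}$$
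Here $\mathbb P(z\in Z^S)\le p_Q(b,z)$. In particular,
$$\tau(b,q)-\tau_Q(b,q)\lesssim d_Q(q)^{2-d}\qquad(b,q\in Q).\tag{2.8}$$

We measure the size of a set $E$ near $z$ by
$$W(E,z)=1+\sum_{q\in E}\langle q-z\rangle^{-17/4}.$$
Since $d-2\ge5$,
$$\sum_{q\in E\setminus\Lambda_k(z)}\tau(z,q)\lesssim k^{-3/4}W(E,z).\tag{2.9}$$

**Lemma 7.** *Put $m_D=\tau(b,q)$ if $D=\{q\}$, and $m_D=1$ if $D=Q^c$. Then*
$$\mathbb E\sum_{z\in Z}W(\mathcal C(b),z)\lesssim m_D.$$
*If $1\le r\le R/4$ and $b,q\in\Lambda_r$ (respectively $Q\subset\Lambda_r$), then*
$$\mathbb E\big[|Z|;\ \mathcal C(b)\not\subset\Lambda_R\big]\lesssim m_D(r/R)^2.$$

*Proof.* Let $D=Q^c$. For any set $Y$, the BK inequality gives
$$\mathbb P(z\in Z,\ b\leftrightarrow Y)\le\sum_{w\in Q}\tau_{Q\setminus A}(b,w)\,p_Q(w,z)\,\mathbb P(w\leftrightarrow Y).\tag{2.10}$$
We have $\sum_v\tau(w,v)\langle v-z\rangle^{-17/4}\lesssim\langle w-z\rangle^{-9/4}$. By (2.4),
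$$\Psi_Q(A,b):=\sum_{w\in Q,\ z\in\partial Q}\tau_{Q\setminus A}(b,w)\,p_Q(w,z)\langle w-z\rangle^{-9/4}\lesssim\sum_{k\ge1}k^{-5/4}\lesssim1.\tag{2.11}$$
This proves the first bound. The second follows from (2.10) with $Y=\Lambda_R^c$, using (2.1) and $\sum_{w\in Q}\tau(b,w)\lesssim r^2$.

Now let $D=\{q\}$, so that $Z\neq\varnothing$ implies $b\leftrightarrow q$. The first bound follows in the same way from
$$\sum_w\tau(b,w)\tau(w,q)\langle w-q\rangle^{-9/4}\lesssim\tau(b,q).$$
For the second, distinguish whether or not $b\leftrightarrow q$ inside $\Lambda_{R/2}$. By (2.8), BK and (2.1), the expectation is at most
$$CR^{2-d}+CR^{-2}\sum_w\tau(b,w)\tau(w,q)\lesssim\tau(b,q)(r/R)^2.\qquad∎$$

## 3. A Liouville theorem

A *solution* is a bounded real function $f$ on states that vanishes when $b\in A$ and satisfies
$$f(A,b)-f(A\cup D,b)=\mathbb E\sum_{z\in Z}f(A\cup E_z,z)\tag{3.1}$$
for every state and barrier. When $D$ is the complement of a box, $f(A\cup D,b)$ is read as $0$.

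Solutions form a vector space that is closed under translations and bounded pointwise limits. They satisfy
$$|f(A,b)-f(A\cup\{q\},b)|\le\|f\|_\infty\,\tau(b,q).\tag{3.2}$$
Suppose that $f\ge0$, that $J\ni b$ is finite, connected and disjoint from $A$, and that $z\notin J$ is adjacent to $J$. Taking $D=\{z\}$ and keeping only the event $\{K=J,\ z\in Z\}$ gives
$$f(A,b)\ge c^{|J|}f(A\cup J,z).\tag{3.3}$$

To construct a solution, choose a sequence $n\to\infty$ along which
$$e(A,b)=\lim\frac{\sum_{y\in\Lambda_n}\tau_{\mathbb Z^d\setminus A}(b,y)}{\sum_{y\in\Lambda_n}\tau(0,y)}$$
exists for every state. The denominator has order $n^2$, while shifting $\Lambda_n$ by a fixed vector changes either sum by $O(n)$. Hence $e$ is invariant under translations and lattice symmetries, $0\le e\le1$, and $e(\varnothing,b)=1$. By Lemma 6, $e$ is a solution.

**Theorem 8.** *Every solution is a multiple of $e$.*

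Let $\phi_\rho(A,b)=\mathbb E|Z|$ for the barrier $\Lambda_\rho^c$, and let $\Phi=\liminf_{\rho\to\infty}\phi_\rho$. By (3.1), every solution satisfies $|f|\le\|f\|_\infty\Phi$. The next lemma gives a reverse bound.

**Lemma 9.** *Let $f\ge0$ be a solution such that $0$ is not a pointwise limit of translates of $f$. Then $f\ge c_f\Phi$ for some $c_f>0$.*

*Proof.* Assume $f\le1$. Let $v$ be one of the $2d$ axis vectors of length $L$, and put $I_k=\{-v,-2v,\dots,-kv\}$ for $k\le\infty$.

**Step 1.** *There is $\varepsilon>0$ such that $f(x+I_k,x)\ge\varepsilon$ for all $x$, all $v$ and all large $k$.*

By (3.2), solutions extend by continuity to sets $A$ that differ from the ray $I_\infty$ in finitely many points. This extension commutes with bounded pointwise limits. If the claim fails for some $v$, then some limit $f'$ of translates of $f$ has $f'(I_\infty,0)=0$.

By (3.3), $f'(I_\infty\cup J,z)=0$ whenever $J\ni0$ is finite, connected, disjoint from $I_\infty$ and adjacent to $z$. Let $f''$ be a subsequential limit of $f'(\cdot+nv)$ as $n\to\infty$. Then $f''(E,z)=0$ whenever $E$ is connected, is adjacent to $z$, and differs from $I_\infty$ in finitely many points. Indeed, for large $n$ the set $E+nv$ has the form $I_\infty\cup J$ above.

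Now let $E$ be finite, connected, adjacent to $z$, and not contained in $\Lambda_m(z)$. We can join $E$ to a tail of $I_\infty$ by a bounded number of axis-parallel segments, with both the segments and the tail outside $\Lambda_m(z)$. The added vertices $q$ satisfy $\sum_q\tau(z,q)\lesssim m^{3-d}$. Hence $f''(E,z)\lesssim m^{3-d}$.

Apply this to the sets $E_z$ in (3.1), with $D=\Lambda_\rho^c$ and $\rho$ large. Using (3.2) to remove $A$, we get
$$f''(A,b)\lesssim\rho^{3-d}+|A|\rho^{2-d}\longrightarrow0.$$
So $f''=0$. This is a contradiction, since $f''$ is a limit of translates of $f$.

**Step 2.** Fix $(A,b)$ and a large $k$, and take $D=\Lambda_\rho^c$ with $\rho$ large. For $z\in\partial\Lambda_\rho$, choose $v$ pointing outwards in a coordinate with $|z_i|>\rho$. Put
$$z^*=z+kv,\qquad J=z^*+I_k,\qquad Y_z=\sum_{q\in A\cup E_z}\tau(z^*,q).$$
Condition on $K$, $Z$ and the labels, with $z\in Z$. Then $J\cap Z=\{z\}$. Let $\mathcal E$ be the event that all edges touching $J$ but not $K$ are closed. Its conditional probability is at least $c^k$.

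On $\mathcal E$ we have $J\cap E_z=\varnothing$. So (3.3), (3.2) and Step 1 give
$$f(A\cup E_z,z)\ge c^kf(A\cup E_z\cup J,z^*)\ge c^k(\varepsilon-Y_z)_+.$$
Both $\mathbf 1_{\mathcal E}$ and $(\varepsilon-Y_z)_+$ are decreasing in the edges not touching $K$. Harris's inequality and (3.1) therefore yield
$$f(A,b)\ge c^{2k}\Big(\varepsilon\,\phi_\rho(A,b)-\mathbb E\sum_{z\in Z}Y_z\Big).$$
For $w\in\Lambda_\rho$ we have $\|w-z^*\|\ge\max(k,\|w-z\|)$, so
$$\sum_q\tau(w,q)\tau(q,z^*)\lesssim\langle w-z^*\rangle^{4-d}\lesssim k^{-3/4}\langle w-z\rangle^{-9/4}.$$
By (2.10),
$$\mathbb E\sum_{z\in Z}Y_z\lesssim|A|\rho^{2-d}+k^{-3/4}\Psi_{\Lambda_\rho}(A,b).$$

Fix $\rho'\ge\|b\|$. In the definition of $\Psi_{\Lambda_\rho}(A,b)$, apply (2.7) with $S=\Lambda_\rho\setminus A$ and $Q=\Lambda_{\rho'}$. The first term of (2.7) contributes $o(1)$ as $\rho\to\infty$. By (2.11), the second contributes at most $C\phi_{\rho'}(A,b)$. Since $\rho'$ is arbitrary, $\limsup_\rho\Psi_{\Lambda_\rho}(A,b)\le C\Phi(A,b)$.

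Thus $f\ge c^{2k}(\varepsilon-Ck^{-3/4})\Phi$, and it remains to take $k$ large. ∎

*Proof of Theorem 8.* Lemma 9 applies to $e$, so $e\asymp\Phi$. For any solution $f$, the number $t(f)=\min\{t:f\le te\}$ is therefore well defined. The nonnegative solution $t(f)e-f$ dominates no positive multiple of $e$. By Lemma 9, some sequence of translates of $f$ converges to $t(f)e$.

Apply this to $\tilde f=f(\cdot+w)-f$, where $w\in\mathbb Z^d$. There are points $x_n$ such that, for every $j$,
$$f(\varnothing,x_n+jw)-f(\varnothing,x_n)\longrightarrow j\,t(\tilde f).$$
Since $f$ is bounded, $t(\tilde f)=0$, and so $f(\cdot+w)\le f$. As $w$ is arbitrary, $f$ is translation invariant. It therefore equals the limit $t(f)e$ of its translates. ∎

## 4. Proof of Theorem 5

Let $M=\max_{\Lambda_R}\tau_S(\cdot,y)$, which we may assume is positive. Define
$$f(A,b)=M^{-1}\big(\tau_{S\setminus A}(b,y)-e(A,b)\tau_S(0,y)\big).$$
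Then $f(\varnothing,0)=0$. For $b,q\in\Lambda_R$ and any $A$,
$$|f(A,b)|\le1,\qquad|f(A,b)-f(A\cup\{q\},b)|\le2\tau(b,q).\tag{4.1}$$
Let $\mathcal X_r$ be the set of states with $A\cup\{b\}\subset\Lambda_r$ and $|A|\le r^{9/2}$. Put
$$\|f\|_r=\max_{\mathcal X_r}|f|,\qquad\varepsilon=r^{-1/4}+(r/R)^2,\qquad N=\|f\|_r+\varepsilon.$$
We will find constants $\theta\in(0,1)$ and $C$ such that
$$\|f\|_{\theta r}\le\tfrac12\|f\|_r+C\varepsilon\qquad(1\le r\le R/4).\tag{4.2}$$

This suffices. For $r\ge\sqrt R$ we have $\varepsilon\le2(r/R)^{1/4}$, so iterating (4.2) gives $\|f\|_r\lesssim(r/R)^{2\gamma}$ for some $\gamma>0$. For $r<\sqrt R$ we then have $\|f\|_r\le\|f\|_{\sqrt R}\lesssim R^{-\gamma}$.

In proving (4.2) we may assume that $r$ is large.

**Step 1: estimates relative to $N$.** Let $\mathcal G=\{\mathcal C(b)\subset\Lambda_R\}$. On $\mathcal G$ the explorations in $S$ and in $\mathbb Z^d$ agree. For barriers as in the second part of Lemma 7, we obtain
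$$f(A,b)-f(A\cup D,b)=\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{z\in Z}f(A\cup E_z,z)\Big]+O(m_D\varepsilon).\tag{4.3}$$

If $(A,z)\in\mathcal X_{r/2}$ and $E\subset\Lambda_R$, then
$$|f(A\cup E,z)|\lesssim N\,W(E,z).\tag{4.4}$$
Indeed, if $|E\cap\Lambda_r|>(r/2)^{9/2}$, then $W(E,z)\gtrsim r^{1/4}$ and we use $|f|\le1$. Otherwise, removing the points outside $\Lambda_r$ leaves a state in $\mathcal X_r$. By (4.1) and (2.9), this costs $O(r^{-3/4}W(E,z))$.

Insert (4.4) into (4.3) with $D=\{q\}$, and use Lemma 7. This improves (4.1) to
$$|f(A,b)-f(A\cup\{q\},b)|\lesssim N\tau(b,q)\qquad\big((A,b)\in\mathcal X_{r/2},\ q\in\Lambda_{r/2}\big).\tag{4.5}$$
The case $q=b$ is immediate.

Next let $(A,z)\in\mathcal X_{r/4}$, $E\subset\Lambda_R$ and $k\le r/4$. Then
$$|f(A\cup E,z)-f(E\cap\Lambda_k(z),z)|\lesssim(\varepsilon+Nk^{-3/4})W(E,z)+N\sum_{q\in A}\tau(z,q).$$
As before, this is trivial if $|E\cap\Lambda_{r/2}|>(r/4)^{9/2}$. Otherwise, remove the points outside $\Lambda_{r/2}$ using (4.1), and the other unwanted points using (4.5).

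Write $\zeta_z=(E_z\cap\Lambda_k(z),z)$. For $(A,b)\in\mathcal X_{r/8}$ and a box $Q$ with $b\in Q\subset\Lambda_{r/8}$, we conclude from (4.3) and Lemma 7 that
$$f(A,b)=\mathbb E\sum_{z\in Z}f(\zeta_z)+O\Big(\varepsilon+Nk^{-3/4}+N\max_{z\in\partial Q}\sum_{q\in A}\tau(z,q)\Big).\tag{4.6}$$

**Step 2: compactness.** Fix a small $\theta$, and suppose that (4.2) fails for every $C$. Then there is a sequence of examples $(S,y,R,r)$ along which $r\to\infty$, $\varepsilon=o(N)$, and
$$\|f\|_{\theta r}\ge(\tfrac12-o(1))N.\tag{4.7}$$
Choose any $z\in\Lambda_{r/4}$ in each example. Along a subsequence, $f(\cdot+z)/N$ converges pointwise to a function bounded by $1$. We may pass to the limit in (4.3), with domination supplied by (4.4) and Lemma 7. The limit is thus a solution, and by Theorem 8 it is a multiple of $e$.

Consequently, for each fixed $k$,
$$f(A,b)=e(A,b)f(\varnothing,z)+o(N),\tag{4.8}$$
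uniformly over $z\in\Lambda_{r/4}$ and $A\cup\{b\}\subset\Lambda_k(z)$.

**Step 3: reflection.** Let $x,x'\in\Lambda_{3\theta r}$ differ in exactly one coordinate, and let $\sigma$ be the reflection exchanging them. Let $Q$ be the part of $\Lambda_{r/16}(x)$ strictly on the same side of the reflecting hyperplane as $x$. Apply (4.6) to $(\varnothing,x)$ in $Q$ and to $(\varnothing,x')$ in $\sigma Q$. By symmetry,
$$f(\varnothing,x)-f(\varnothing,x')=\mathbb E\sum_{z\in Z}\big(f(\zeta_z)-f(\sigma\zeta_z)\big)+O(Nk^{-3/4})+o(N).$$
If $z$ is within distance $L$ of the hyperplane, the summand is $o(N)$, by (4.8) and the invariance of $e$. The expected number of other $z\in Z$ is $O(\theta)$, by (2.2), and each contributes at most $2N$.

Starting from $f(\varnothing,0)=0$ and changing one coordinate at a time, we obtain
$$|f(\varnothing,z)|\le C(\theta+k^{-3/4})N+o(N)\qquad(z\in\Lambda_{3\theta r}).$$

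**Step 4: conclusion.** For $(A,b)\in\mathcal X_{\theta r}$, apply (4.6) with $Q=\Lambda_{2\theta r}$. Its last error term is $O(N(\theta r)^{9/2+2-d})=o(N)$. By (4.8) and Step 3,
$$\|f\|_{\theta r}\le C(\theta+k^{-3/4})N+o(N),$$
with $C$ independent of $\theta$ and $k$. For small $\theta$ and large $k$, this contradicts (4.7). ∎

## 5. A mean value property

**Proposition 10.** *For every large integer $\rho$ there is a probability measure $H_\rho$ on $\partial\Lambda_\rho$, invariant under coordinate permutations and sign changes, with the following property. Let $S\subset\mathbb Z^d$ and $y\notin\Lambda_{2\rho}$. Put $u=\tau_S(\cdot,y)$ and $M=\max_{\Lambda_{2\rho}}u$. Then*
$$u(0)-\sum_zH_\rho(z)u(z)\le CM\Big(\rho^{-\delta}+\rho^{1-d}\,\#\{z\in\partial\Lambda_\rho\cap S:\Lambda_{\sqrt\rho}(z)\not\subset S\}\Big).\tag{5.1}$$
*If $\Lambda_{2\rho}\subset S$, the absolute value of the left side is at most $CM\rho^{-\delta}$.*

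*Proof.* Let $Q=\Lambda_\rho$. Let $K,Z$ come from the exploration in $\mathbb Z^d$ with state $(\varnothing,0)$ and barrier $Q^c$.

**Step 1: two estimates.** For $z,z'\in\partial Q$ and $s\ge1$, we claim that
$$\mathbb P(z,z'\in Z)\lesssim\rho^{1-d}\langle z-z'\rangle^{3-d},\tag{5.2}$$
$$\sum_{z'\in\partial Q\cap\Lambda_s(z)}\mathbb P(z,z'\in\mathcal C_S(y))\lesssim s^{7/2}M.\tag{5.3}$$

The probability in (5.2) is at most $\sum_w\tau_Q(0,w)p_Q(w,z)p_Q(w,z')$. The terms with $\|w\|<\rho/2$ contribute $O(\rho^{4-2d})$. For the others, (2.3) gives $\tau_Q(0,w)\lesssim\rho^{1-d}\langle w-z\rangle$. By (2.4), they contribute at most
$$C\rho^{1-d}\sum_w\langle w-z\rangle^{2-d}\langle w-z'\rangle^{1-d}\lesssim\rho^{1-d}\langle z-z'\rangle^{3-d}.$$

For (5.3), let $P=\partial Q\cap\Lambda_s(z)$. This set lies in a bounded number of coordinate hyperplanes, so $\sup_a\sum_{q\in P}\langle a-q\rangle^{4-d}\lesssim s^3$. We also have $\tau(a,w)\tau(w,a')\lesssim\tau(a,a')(\tau(a,w)+\tau(w,a'))$. It follows that
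$$\sum_{q\in P}\sum_w\tau(a,w)\tau(w,a')\tau(w,q)\lesssim s^3\tau(a,a').$$
Removing leaves one at a time in the tree-graph bound gives $\mathbb E|\mathcal C(v)\cap P|^m\le C_ms^{3m}$ for all $v$ and $m$.

Suppose that $|\mathcal C_S(y)\cap P|\ge3t$, and take a spanning tree of $\mathcal C_S(y)$. Choose a vertex whose removal leaves at most half of the tree's $P$-vertices in each branch. Grouping these branches covers the tree by two edge-disjoint subtrees, each with at least $t$ vertices of $P$. One of them connects $y$ to $P$ in $S$, an event of probability at most $|P|M$. By BK and Markov's inequality,
$$\mathbb P(|\mathcal C_S(y)\cap P|\ge3t)\le|P|M\cdot|P|\,C_m(s^3/t)^m.$$
The left side of (5.3) is therefore at most $3tM+C_m|P|^3(s^3/t)^mM$. Take $t=s^{7/2}$ and $m=6d$.

**Step 2: localisation.** Put $\ell=\rho^{1/(4d)}$ and $k=\ell^{1/d}$. Call $z\in Z$ *successful* if $z\leftrightarrow y$ in $S\setminus K$, and let $U$ be the probability that some vertex is successful. The last-exit argument of Lemma 6 gives $u(0)\le U$, with equality if $Q\subset S$.

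Let $U'$ be the expected number of successful $z$ that are preceded by no successful vertex in $\Lambda_k(z)$. Given $K$ and $Z$, the edges not touching $K$ have their original law. Summing (5.2) and (5.3) over dyadic scales, we get
$$0\le U'-U\le\sum_{\|z-z'\|>k}\mathbb P(z,z'\in Z)\,\mathbb P(z,z'\in\mathcal C_S(y))\lesssim M\sum_{j\ge0}(2^jk)^{13/2-d}\lesssim Mk^{-1/2}.$$

Let $Y_z^S$ be the union of the clusters in $S\setminus K$ of the vertices of $Z\cap\Lambda_k(z)$ preceding $z$. Write $Y_z=Y_z^{\mathbb Z^d}$. As in Lemma 6, with $F(A,b)=\tau_{S\setminus A}(b,y)$,
$$U'=\mathbb E\sum_{z\in Z}F(K\cup Y_z^S,z).$$

**Step 3: the kernel.** Put $A_z=(K\cup Y_z)\cap\Lambda_\ell(z)$, and define
$$\widetilde H(z)=\mathbb E\big[\mathbf 1_{\{z\in Z\}}\,e(A_z,z)\big].$$
This kernel has the required symmetry and does not depend on $S$ or $y$.

Suppose that $\Lambda_{\sqrt\rho}(z)\subset S$. Given $K$ and $Z$, (2.1) shows that $Y_z\subset\Lambda_\ell(z)$ except with probability $O(k^d\ell^{-2})=O(\ell^{-1})$. On that event $Y_z^S=Y_z$. Use (2.6) and (2.9) to remove $K\setminus\Lambda_\ell(z)$, and then apply Theorem 5 around $z$ with $r=\rho^{1/4}$ and $R=\sqrt\rho$. This gives
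$$F(K\cup Y_z^S,z)=e(A_z,z)u(z)+O\big(M\ell^{-3/4}W(K,z)+M\rho^{-\gamma/4}\big).$$
By Lemma 7, these errors have total expectation $O(M\rho^{-\delta})$.

Vertices $z\notin S$ contribute nothing to either $U'$ or $\sum_z\widetilde H(z)u(z)$. Each remaining vertex contributes $O(M\rho^{1-d})$ to both. Hence $|U-\sum_z\widetilde H(z)u(z)|$ is bounded by the right side of (5.1).

Finally, take $S=\mathbb Z^d$ and let $y\to\infty$. Theorem 5 and (H) give $u(z)/u(0)\to1$, so $\widetilde H$ has mass $1+O(\rho^{-\delta})$. Let $H_\rho$ be its normalisation. ∎

## 6. The Dirichlet problem

From now on $\Omega$ is $\kappa$-NTA. Let $X_t$ be Brownian motion, with expectation $\mathbf E_x$, and let $T_O$ be its exit time from an open set $O$. The exterior ball condition has two standard consequences, both obtained by iterating over geometric scales. For some $\alpha>0$:

- **(E1)** If $d_\Omega(x)\le t\le t'$, then with probability at least $1-C(t/t')^\alpha$, Brownian motion from $x$ reaches distance $t/(2\kappa)$ from $\Omega$ before leaving $B(x,t')$.
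- **(E2)** The $t$-neighbourhood of $\partial\Omega$ occupies a fraction at most $C(t/t')^\alpha$ of any ball of radius $t'\ge t$.

Fix $y\in\mathbb Z^d$. For $x\in\mathbb R^d$, put $u(x)=\tau_\Omega([x],y)$, where $[x]$ is a nearest lattice point. Let $M(x,R)$ be the maximum of $u$ over the lattice points of $B(x,R)$. Fix a smooth probability density $\psi$ that is positive exactly on $B(0,1)$, and set
$$u_s(x)=\sum_{z\in\mathbb Z^d}s^{-d}\,\psi\big((x-z)/s\big)\,u(z).$$
The following hold for large $R$ and $s$.

- **(P1)** If $B(x,R)\subset\Omega\setminus\{y\}$, $1\le r\le R/2$ and $|x'-x|\le r$, then $|u(x')-u(x)|\lesssim(r/R)^\gamma M(x,R)$.
- **(P2)** If $|x-y|>2s$, then $u(x)\lesssim u_s(x)$.
- **(P3)** If $|x-y|>2s$, then $\Delta u_s(x)\ge-Cs^{-2-\delta}M(x,2s)$. If also $B(x,2s)\subset\Omega$, then $|\Delta u_s(x)|\le Cs^{-2-\delta}M(x,2s)$.

Property (P1) is Theorem 5 with $A=\varnothing$. For (P2), use (2.7) and (2.4) in $\Lambda_\rho([x])$, and average over $\rho\in[cs,2cs]$.

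For (P3), average the translates of Proposition 10 against $\psi$, with $\rho=o(s)$. By (E2), the counting term in (5.1) averages to $O(s^{-\alpha/2})$. Hence
$$\sum_zH_\rho(z)u_s(x+z)-u_s(x)\ge-C\rho^{-\delta}M(x,2s),$$
with a two-sided bound if $B(x,2s)\subset\Omega$. By symmetry and Taylor's formula, the left side equals
$$\tfrac12\sigma_\rho^2\,\Delta u_s(x)+O\big(\rho^3s^{-3}M(x,2s)\big),\qquad\text{where }\sigma_\rho^2\asymp\rho^2.$$
Taking $\rho=\lfloor s^{1-\delta/4}\rfloor$ proves (P3), with a smaller exponent.

**Lemma 11.** *There is $\delta>0$ such that the following holds for large $r$. Let $O$ be an open set of diameter at most $r$, and let $O^+$ be its $r^{1-\delta}$-neighbourhood. Suppose that $y\notin O^+$ and that $u\le M$ on $O^+\cap\mathbb Z^d$. Then, for $x\in O\cap\Omega$,*
$$\big|u(x)-\mathbf E_x[u(X_{T_O});\,T_O<T_\Omega]\big|\lesssim r^{-\delta}M.$$

*Proof.* Normalise $M=1$. Choose $\eta>0$ so small that, with $s=r^{1-4\eta}$, the errors in (P3) are $O(r^{-2-\eta})$. Put $t_j=r^{j\eta}s$ for $j=1,2,3$. We take the exponent in the statement to be smaller than $\eta$, so that all the balls used below lie in $O^+$.

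Suppose that $x\in\overline O$ and $d_\Omega(x)\le2t_2$. Run Brownian motion until it leaves $B(x,t_3)$ or reaches distance $s$ from $\Omega$, where $u_s=0$. By (P2), Itô's formula, (P3) and (E1),
$$u(x)\lesssim u_s(x)\lesssim(t_2/t_3)^\alpha+r^{-\eta}\lesssim r^{-\delta}.\tag{6.1}$$

Let $O'=\{x\in O\cap\Omega:d_\Omega(x)>t_1\}$. On $\overline{O'}$, property (P1) gives $|u-u_s|\lesssim(s/t_1)^\gamma+s^{-1}$, and (P3) gives $|\Delta u_s|\lesssim r^{-2-\eta}$. Since $\mathbf E_xT_{O'}\lesssim r^2$,
$$u(x)=\mathbf E_xu(X_{T_{O'}})+O(r^{-\delta})\qquad(x\in O').\tag{6.2}$$

The function $v(x)=\mathbf E_x[u(X_{T_O});T_O<T_\Omega]$ satisfies (6.2) with no error, and equals $u$ on $\partial O\cap\Omega$. If $x\in O\cap\Omega$ and $d_\Omega(x)\le t_1$, then by (E1) Brownian motion leaves $\Omega$ before travelling distance $t_2$, except with probability $O(r^{-\alpha\eta})$. Together with (6.1), this shows that both $u(x)$ and $v(x)$ are $O(r^{-\delta})$.

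Thus $|u-v|\lesssim r^{-\delta}$ on $(O\cap\Omega)\setminus O'$ and on $\partial O'$. By (6.2), the same bound holds in $O'$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

We use the following classical facts about NTA domains [JK, Ai]. The constants, including $\beta>0$ and $B\ge1$, depend only on $d$ and $\kappa$.

**(N1) Harnack chains.** For $x,y\in\Omega$ and $R=|x-y|$,
$$G_\Omega(x,y)\gtrsim R^{2-d}\min(1,d_\Omega(x)/R)^B\min(1,d_\Omega(y)/R)^B.$$

For the next two facts, let $\xi\in\partial\Omega$. Let $g$ be either a multiple of $G_\Omega(\cdot,y)$ with $|y-\xi|\ge2r$, or the function $h$ of a Lipschitz cone. Put $m(r)=\sup_{\Omega\cap B(\xi,r)}g$.

**(N2) Carleson estimate.** We have $m(r)\lesssim(r/d_\Omega(x))^Bg(x)$ for $x\in\Omega\cap B(\xi,r)$. In particular, $m(r)\lesssim\theta^{-B}m(\theta r)$ for $\theta\le1$.

**(N3) Boundary Harnack principle.** Let $f$ be bounded and harmonic in $\Omega\cap B(\xi,r)$, and vanish continuously on $\partial\Omega\cap B(\xi,r)$. There is $\mu$ with $|\mu|\lesssim\|f\|_\infty/m(r)$ such that, for all $\theta\le1/2$,
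$$|f/g-\mu|\lesssim\theta^\beta\|f\|_\infty/m(r)\quad\text{on }\Omega\cap B(\xi,\theta r).$$
The case of signed $f$ follows from the positive case by splitting the boundary data.

### Step 1: the whole space

Take $\Omega=\mathbb R^d$ and $y=0$. Fix a small $\eta_0>0$, and put $r_-=r^{1-2\eta_0}$ and $r_+=r^{1+\eta_0}$. Apply Lemma 11 in the annulus $\{r_-<|x|<r_+\}$. Its error is $O(r_+^{-\delta}r_-^{2-d})$, which is $O(r^{2-d-\eta_0})$ if $\eta_0$ is small enough.

Let $T$ be the hitting time of the inner sphere. Both $u(x)$ and $\mathbf E_x[u(X_T);T<\infty]$ are $O(r_+^{2-d})$ on the outer sphere. Hence, for $r/2\le|x|\le4r$,
$$u(x)=\mathbf E_x[u(X_T);T<\infty]+O(r^{2-d-\eta_0})=c_r|x|^{2-d}+O(r^{2-d-\eta_0}).$$
The second equality uses the Poisson kernel of the exterior of a ball, and $c_r$ does not depend on $x$. Comparing overlapping ranges gives $|c_r-c_{2r}|\lesssim r^{-\eta_0}$. Therefore
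$$\tau(0,x)=a_*|x|^{2-d}\big(1+O(|x|^{-\eta_0})\big),\tag{7.1}$$
and $a_*>0$ by (H).

### Step 2: an absolute estimate

Return to a general $\Omega$, and put $g=a_*G_\Omega(\cdot,y)$. Let $x\in\Omega$ and $r=|x-y|$, and suppose that $r$ is large and $d_\Omega(y)\ge r^{1-\eta_0}$. Apply Lemma 11 in the annulus of radii $r_\pm$ around $y$. The function $g$ satisfies the same formula with no error.

On the outer sphere, $u$ and $g$ are $O(r_+^{2-d})$. On the inner sphere, (7.1), (2.8) and the Brownian analogue of (2.8) give
$$|u-g|\lesssim r_-^{2-d-\eta_0}+d_\Omega(y)^{2-d}.$$
That sphere is hit with probability at most $(r_-/r)^{d-2}$. We conclude that
$$|u(x)-g(x)|\lesssim|x-y|^{2-d-\eta_0/2}.\tag{7.2}$$

### Step 3: descent to the boundary

**Lemma 12.** *Let $\xi\in\partial\Omega$ and $R\le|\xi-y|/2$. Suppose that $|u-g|\le\varepsilon\,m(R)$ on $\Omega\cap B(\xi,R)$. Then, for $1\le r\le R$,*
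$$|u-g|\lesssim(\varepsilon+r^{-\delta})\,m(r)\quad\text{on }\Omega\cap B(\xi,r).$$

*Proof.* Let $r_j=\theta^jR$, for a small constant $\theta$. We construct numbers $c_j$, starting with $c_0=1$, and put
$$\varepsilon_j=m(r_j)^{-1}\sup_{\Omega\cap B(\xi,r_j)}|u-c_jg|,\qquad\omega_j=r_j^{-\delta}(|c_j|+\varepsilon_j).$$
As long as $r_j$ exceeds a large constant, Lemma 11 applies in $B(\xi,r_j/2)$. It gives a harmonic function $v$ on $\Omega\cap B(\xi,r_j/2)$ with $|u-v|\lesssim\omega_jm(r_j)$. By (E1), $v$ vanishes continuously on $\partial\Omega\cap B(\xi,r_j/2)$.

Apply (N3) to $v-c_jg$, and set $c_{j+1}=c_j+\mu$. Using (N2), we get
$$|c_{j+1}-c_j|\le C_1(\varepsilon_j+\omega_j),\qquad\varepsilon_{j+1}\le C_1\theta^\beta\varepsilon_j+C_\theta\,\omega_j,$$
with $C_1\ge1$ independent of $\theta$. Fix $\theta$ so that $C_1\theta^\beta\le1/2$. Then $N_j=|c_j-1|+2C_1\varepsilon_j$ satisfies
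$$1+N_{j+1}\le(1+N_j)(1+Cr_j^{-\delta}).$$
Since $\sum_{i<j}r_i^{-\delta}\lesssim r_j^{-\delta}$, it follows that $N_j\lesssim\varepsilon+r_j^{-\delta}$. This proves the claim for $r=r_j$. Intermediate and bounded values of $r$ follow from (N2). ∎

### Step 4: conclusion

Let $x,y$ be as in Theorem 1. Put $R=|x-y|$ and $\eta=\eta_0/(4B)$, and let $\xi\in\partial\Omega$ be nearest to $x$. By (N1), we may assume that $R$ is large.

*Case 1: $d_\Omega(y)\ge(2R)^{1-\eta}$.* If $d_\Omega(x)\ge R/10$, then (N1) gives $g(x)\gtrsim R^{2-d-\eta_0/4}$, and (7.2) proves the theorem.

Otherwise, (N1) gives $m(R/4)\gtrsim R^{2-d-\eta_0/4}$. By (7.2), Lemma 12 applies in $B(\xi,R/4)$ with $\varepsilon\lesssim R^{-\eta_0/4}$. Take $r=2d_\Omega(x)$, so that $m(r)\lesssim g(x)$ by (N2). We obtain $|u(x)-g(x)|\lesssim d_\Omega(x)^{-\delta}g(x)$.

By symmetry, only the following case remains.

*Case 2: $d_\Omega(x),d_\Omega(y)<(2R)^{1-\eta}$.* Call a point $z\in\Omega\cap B(\xi,R/3)$ *deep* if $d_\Omega(z)\ge(8R)^{1-\eta}$. For deep $z$, Case 1 applied to the pair $(y,[z])$ gives
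$$u(z)=g(z)\big(1+O(d_\Omega(y)^{-\delta})\big).\tag{7.3}$$

Fix an integer $k$. If $z$ is not deep, apply Lemma 11 in $B(z,R/(24k))$, together with (E1). This gives
$$u(z)\le C_kR^{-\delta}M\big(z,R/(12k)\big),$$
with $\delta$ independent of $k$. Start from a non-deep $z\in B(\xi,R/4)$ and iterate this inequality. Stop on reaching a deep point, where we use (7.3), or after $k$ steps. We find
$$u(z)\le C_k\big(R^{-\delta}m(R/3)+R^{-k\delta}\big).$$
Since $d_\Omega(y)\ge1$, (N1) gives $m(R/4)\gtrsim R^{2-d-B}$. For a large enough constant $k$, we thus have $u(z)\lesssim R^{-\delta}m(R/4)$. By (E1) and (N2), the same bound holds for $g(z)$.

Together with (7.3), this verifies the hypothesis of Lemma 12 in $B(\xi,R/4)$, with $\varepsilon\lesssim d_\Omega(y)^{-\delta}$. Taking $r=2d_\Omega(x)$ proves Theorem 1. ∎

*Proof of Corollary 2.* Lemma 11 and Steps 1–4 used only symmetry, monotonicity in the domain, (H), (2.8) and (P1)–(P3). All of these also hold for $g_S$. Indeed, $g_S(\cdot,y)$ is discretely subharmonic off $y$ and harmonic in $S\setminus\{y\}$, so Taylor's formula gives (P3). The other properties are standard Green function, gradient and exit-distribution estimates [LL]. Thus Theorem 1 holds for $g_S$, with a different amplitude.

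Choose $r_0$ large. If $d_\Omega(x'),d_\Omega(y')\ge r_0$, then $\tau_S(x',y')\asymp g_S(x',y')$. Indeed, both are comparable to $G_\Omega(x',y')$ when $|x'-y'|\ge r_0/2$, and both are comparable to $1$ otherwise. Moving an endpoint along an edge of $S$ changes $\tau_S$ by a bounded factor, by Harris's inequality. The same is true of $g_S$, by the Markov property. ∎

## 8. Cones and the corner

### Proof of Theorem 4

Constants may now depend on $\Gamma$ and $x$. We first record that
$$\tau_\Gamma(w,w')\lesssim\langle w-w'\rangle^{2-d}\big(\langle w\rangle/\langle w'\rangle\big)^\lambda\qquad(|w|\le|w'|).\tag{8.1}$$
The corresponding bound for $G_\Gamma$ follows from (N3) with $g=h$. Choose $v\in\mathbb Z^d$ such that $\Gamma+v\subset\{z\in\Gamma:d_\Gamma(z)\ge1\}$. Then $\tau_\Gamma(w,w')\le\tau_\Gamma(w+v,w'+v)$, so Theorem 1 gives (8.1).

Similarly, (N1), (N3) with $f=h$, Theorem 1 and Harris's inequality give, for each fixed $c>0$,
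$$\tau_\Gamma(x,y)\gtrsim|y|^{2-d-\lambda}\qquad\text{for large }y\in\Gamma\cap\mathbb Z^d\text{ with }d_\Gamma(y)\ge c|y|.\tag{8.2}$$

**The two-point function.** Let $u(y)=\tau_\Gamma(x,[y])$, and put $r_\pm=r^{1\pm\eta}$ with $\eta$ small. Let $T$ be the hitting time of $\{|y|=r_-\}$, and set
$$f(y)=\mathbf E_y[u(X_T);T<T_\Gamma].$$
By (8.1), the Kelvin transform of $f$ is $O(r_-^{-\lambda})$ on $\Gamma\cap B(0,1/r_-)$. It is harmonic there and vanishes on $\partial\Gamma$. By (N3), there is $c_r=O(1)$ such that
$$f(y)=\big(c_r+O((r_-/|y|)^\beta)\big)h^*(y)\qquad(|y|\ge2r_-).$$
The functions $u$ and $f$ agree on $\Gamma\cap\{|y|=r_-\}$, and both are $O(r_+^{2-d-\lambda})$ on $\{|y|=r_+\}$. Lemma 11 in the annulus between these spheres has error $O(r_+^{-\delta}r_-^{2-d-\lambda})$. For small $\eta$, and a new $\delta>0$, we therefore get
$$u(y)=c_rh^*(y)+O(r^{2-d-\lambda-\delta})\qquad(y\in\Gamma,\ r/2\le|y|\le4r).$$
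Hence $|c_r-c_{2r}|\lesssim r^{-\delta}$. This proves the asymptotic formula with $V(x)=\lim c_r$, which is positive by (8.2).

**The upper bound on one arm.** By BK and (2.1),
$$\mathbb P(\mathcal C_\Gamma(x)\not\subset\Lambda_n)\lesssim n^{-2}\sum_w\tau_{\Gamma\cap\Lambda_{n/2}}(x,w),$$
where $w$ ranges over the $O(n^{d-1})$ vertices of $\Lambda_{n/2}$ with a neighbour outside it. Each such $w$ is within distance $L$ of a face of $\Lambda_{n/2}$. Apply (2.7) from $w$, in the box of radius $n/8$ around $w$ cut off along that face. By (2.2) and (8.1), each summand is $O(n^{-1}n^{2-d-\lambda})$. The total is $O(n^{-2-\lambda})$.

**Moments.** Let $N_s=|\mathcal C_\Gamma(x)\cap(\Lambda_{2s}\setminus\Lambda_s)|$. The tree-graph inequality gives $\mathbb EN_s^m\le C_m\mathcal T_m(x)$, where
$$\mathcal T_1(w)=\sum_{q\in\Lambda_{2s}\setminus\Lambda_s}\tau_\Gamma(w,q),\qquad\mathcal T_m(w)=\sum_{w'}\tau_\Gamma(w,w')\sum_{i=1}^{m-1}\mathcal T_i(w')\mathcal T_{m-i}(w').$$
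Put $\chi(w)=\min\{(\langle w\rangle/s)^\lambda,(s/\langle w\rangle)^{d-2}\}$. Then (8.1) gives
$$\mathcal T_1\lesssim s^2\chi,\qquad\sum_{w'}\tau_\Gamma(w,w')\chi(w')^2\lesssim s^2\chi(w).$$
To check the second bound when $\langle w\rangle\le s$, split the sum at $\langle w'\rangle=2\langle w\rangle$. The two parts are $O(\langle w\rangle^2(\langle w\rangle/s)^{2\lambda})$ and $O(\langle w\rangle^\lambda s^{2-\lambda})$. When $\langle w\rangle>s$, use (H) and $2(d-2)>d$.

By induction, $\mathcal T_m\le C_ms^{4m-2}\chi$. Hence
$$\mathbb EN_s^m\le C_ms^{4m-2-\lambda}.\tag{8.3}$$

**The lower bounds.** By (8.2), $\mathbb EN_s\gtrsim s^{2-\lambda}$ for large $s$. We have also shown that $\mathbb P(N_s>0)\lesssim s^{-2-\lambda}$. For small $c$, it follows that $\mathbb E[N_s;N_s\ge cs^4]\gtrsim s^{2-\lambda}$. The Cauchy–Schwarz inequality and (8.3) now give
$$\mathbb P(N_s\ge cs^4)\gtrsim s^{-2-\lambda}.$$
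This proves the lower bounds for both the arm and the volume.

**The upper bound on the volume.** Suppose that $\mathcal C_\Gamma(x)\subset\Lambda_n$ and $|\mathcal C_\Gamma(x)|\ge3n^4$, with $n$ large. Then $N_s\ge n^3s$ for some dyadic $s\le n$. Choose $m$ with $3m>2+\lambda$. By (8.3) and Markov's inequality,
$$\mathbb P(|\mathcal C_\Gamma(x)|\ge3n^4)\lesssim n^{-2-\lambda}+n^{-3m}\sum_{\text{dyadic }s\le n}s^{3m-2-\lambda}\lesssim n^{-2-\lambda}.\qquad∎$$

### Proof of Theorem 3

Let $\Gamma=(0,\infty)^d$, so that $h(y)=y_1\cdots y_d$ and $\lambda=d$. Let $\Omega=(0,2n+2)^d$, $x=(1,\dots,1)$ and $o=(n+1)x$. With $u(y)=\tau_\Omega(x,[y])$, the required probability is $u(o)$.

Put $r=n^{1-\eta}$ with $\eta$ small, and let $O=\{r<|y|<4dn\}$. For $y\in\Gamma$ with $|y|=r$, apply (2.7) from $[y]$, with $S=\Gamma$ and $Q=\Omega\cap\mathbb Z^d$. By (2.4) and (8.1),
$$0\le\tau_\Gamma(x,[y])-u(y)\lesssim n^{2-2d}.$$
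Theorem 4 then gives
$$u(y)=V(x)h^*(y)+O(r^{2-2d-\delta}+n^{2-2d})\qquad(y\in\Gamma,\ |y|=r).$$

Brownian motion from $o$ can leave $O$ before $\Omega$ only through the inner sphere. It hits that sphere with probability $O((r/n)^{d-2})$. For small $\eta$, and a new $\delta>0$, Lemma 11 therefore yields
$$u(o)=V(x)\,\mathbf E_o[h^*(X_{T_O});T_O<T_\Omega]+O(n^{2-2d-\delta}).$$

The function $h^*$ is harmonic in $\Gamma$, and $0\le h^*\lesssim n^{2-2d}$ on $\partial\Omega\setminus\{0\}$. Put $w(y)=h^*(y)-\mathbf E_yh^*(X_{T_\Omega})$. By optional stopping,
$$\mathbf E_o[h^*(X_{T_O});T_O<T_\Omega]=w(o)+O\big(n^{2-2d}(r/n)^{d-2}\big).$$
The same identity at any $y\in\Omega$, with $r\to0$, shows that $w\ge0$. Since $w$ is harmonic and unbounded near $0$, it is strictly positive. By scaling, $w(o)=c'(n+1)^{2-2d}$, where $c'>0$ does not depend on $n$. The theorem follows with $c=c'V(x)$. ∎

## References

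- [Ai] H. Aikawa, Boundary Harnack principle and Martin boundary for a uniform domain, *J. Math. Soc. Japan* 53 (2001).
- [AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).
- [AN] M. Aizenman, C. M. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984).
- [ASS] A. Asselah, B. Schapira, P. Sousi, Capacity in high dimensional percolation, arXiv:2509.21253.
- [B] A. Blanc-Renaudie, Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior, arXiv:2609.20764.
- [BH] A. Blanc-Renaudie, T. Hutchcroft, Super-Brownian limits and the $k$-point function for high-dimensional percolation, arXiv:2607.22387.
- [CCFK] M. Cabezas, D. Croydon, A. Fribergh, N. Kawamoto, Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions, arXiv:2607.24561.
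- [CCHS1] S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe, Robust construction of the incipient infinite cluster in high dimensional critical percolation, arXiv:2502.10882.
- [CCHS2] S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe, Convergence of $k$-point functions in high dimensional percolation, arXiv:2604.08462.
- [CH] S. Chatterjee, J. Hanson, Restricted percolation critical exponents in high dimensions, *Comm. Pure Appl. Math.* 73 (2020); arXiv:1810.03750.
- [CHS] S. Chatterjee, J. Hanson, P. Sosoe, Subcritical connectivity and some exact tail exponents in high dimensional percolation, *Comm. Math. Phys.* (2023); arXiv:2107.14347.
- [DP] H. Duminil-Copin, R. Panis, An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$, arXiv:2410.03647.
- [FH] R. Fitzner, R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, *Electron. J. Probab.* 22 (2017).
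- [Ha] T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals, *Ann. Probab.* 36 (2008).
- [HHS] T. Hara, R. van der Hofstad, G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, *Ann. Probab.* 31 (2003).
- [Hu] T. Hutchcroft, Power-law bounds for critical long-range percolation below the upper-critical dimension, *Probab. Theory Related Fields* 181 (2021).
- [JK] D. Jerison, C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, *Adv. Math.* 46 (1982).
- [KN] G. Kozma, A. Nachmias, Arm exponents in high dimensional percolation, *J. Amer. Math. Soc.* 24 (2011).
- [LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
- [PS1] R. Panis, B. Schapira, Sharp bounds on the half-space two-point function for high-dimensional Bernoulli percolation, arXiv:2512.13624.
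- [PS2] R. Panis, B. Schapira, On reversing the Simon–Lieb inequality in high-dimensional percolation, arXiv:2605.30299.
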